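\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\oG}{\overline G}
\newcommand{\oQ}{\overline Q}
\newcommand{\oOm}{\overline\Omega}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\d{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Soliton resolution for quantum KdV and ILW]{Soliton resolution for the quantum KdV and Intermediate Long Wave hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

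\begin{document}

\begin{abstract}
We realize the quantum KdV and Intermediate Long Wave hierarchies of Buryak and Rossi as field theories on the infinite line, and we determine their particles and their long-time behaviour at arbitrary coupling. The Hamiltonians are commuting self-adjoint operators on the Fock space. Their joint spectrum is that of a gas of particles and holes, with a dispersion relation given by the Gamma function. Every state resolves into these excitations: along the rays $x=vt$, each conserved density converges strongly to a sum of one-particle contributions, with no remainder and with the same rapidities in the past and in the future. The proof uses no Bethe ansatz. It rests on the recursion for the double ramification hierarchy and on Mumford's formula for the Hodge bundle.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The quantum double ramification hierarchy of Buryak and Rossi \cite{BR16} attaches infinitely many commuting local Hamiltonians to a cohomological field theory. Its two basic examples quantize the Korteweg--de Vries (KdV) and the Intermediate Long Wave (ILW) hierarchies. In the first case the energy is
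$$
\int {:}\,\frac{u^3}{6}+\frac{\sigma}{24}u_x^2\,{:}\ \frac{dx}{2\pi},
$$
where $u$ is a chiral boson. These systems were put forward as integrable quantum field theories. The basic questions about such a theory are what its particles are, and whether every state eventually breaks up into them. The second is the problem of \emph{asymptotic completeness}, whose classical counterpart is soliton resolution \cite{ES83,GGM26}. It has a meaning only on the infinite line and for numerical values of the coupling. In this paper we answer both questions for both hierarchies.\\

Most earlier work concerns the circle. There the dispersionless hierarchy is diagonalized by Schur polynomials \cite{Dub16}, quantum KdV has been studied through its dispersive expansion and its traces \cite{RY21,IR24}, and a Bethe ansatz is known for integrals of motion of ILW type \cite{Lit13,FJMM17}; see also \cite{BH26}. On the line, Pogrebkov \cite{Pog01,Pog03} defined the KdV Hamiltonian and solved the case $\sigma=0$ by free fermions. Pustilnik and Matveev \cite{PM15} derived two branches of excitations, non-rigorously, from limits of the Lieb--Liniger and Toda models. Matveev \cite{Mat23} conjectured that these branches bound the whole spectrum.

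The Hamiltonian conserves neither the number of bosons nor the number of fermion pairs, and there is no mass gap, so $N$-body scattering theory does not apply. Asymptotic completeness is known for the interacting models of \cite{Lec08,DT11}, but these are built from a prescribed scattering matrix rather than from a Hamiltonian. For massless theories, a natural criterion is that the particles seen by late-time detectors account for all the energy and momentum of every state \cite[Section 7]{BD}. We prove completeness in this sense, for all conserved quantities at once.\\

Our main result is Theorem~\ref{thm:main}. It gives explicit functions $w_0,w_1,\ldots$ of a real \emph{rapidity} $\theta$ and a projection-valued measure on configurations $\{\theta_i\}$ such that the Hamiltonians are
$$
\oG_d=\sum_i\sgn(\theta_i)\,w_d(\theta_i).
$$
Moreover, the densities evolved with $\oG_1$ satisfy, in the strong operator topology,
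$$
\lim_{t\to\pm\infty}\int F(x/t)\,G_d(x,t)\,\frac{dx}{2\pi}=\sum_iF\big(v(\theta_i)\big)\sgn(\theta_i)\,w_d(\theta_i),\qquad v=\frac{dw_1}{dw_0}.
$$
The same holds for every higher flow. Thus each state splits into freely moving particles and holes, and scattering preserves every individual momentum. For KdV the two kinds of excitations turn into phonons and classical solitons at large momentum, and we obtain on the line the shape of the spectrum conjectured in \cite{Mat23}.\\

The proof has two geometric ingredients. The first is that the recursion of \cite{BR16} can be integrated: each Fourier mode of the generating series of densities is unitarily conjugate to a Fourier mode of $u$. For free fermions on the circle this is a familiar property of the operators $\mathcal E_k(z)$ of \cite{OP06}. In the interacting theory it lets us resum infinite combinations of Hamiltonians. The second is Mumford's formula, whose boundary terms add up to a commutator. It therefore computes the time average of one distinguished current, and the symmetry of the matrix of currents then gives all the others.

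The operators in this step are of the bilocal, or $T\overline T$, type studied in \cite{BBL09,SZ17}. Their link with currents, and the use of the symmetry, come from the physics of generalized hydrodynamics \cite{BPP21,YS20}.\\

We construct the hierarchies on the line in Section~\ref{sec:line} and integrate the recursion in Section~\ref{sec:resum}. Section~\ref{sec:transport} treats the dynamics, and Section~\ref{sec:spectrum} finds the spectrum and completes the proof. The two examples are made explicit in Section~\ref{sec:examples}. Two general estimates on the Fock space are left to the Appendix.

\section{The quantum double ramification hierarchy on the line}\label{sec:line}

In this section we introduce a class of fields acting on the Fock space and show that the densities of \cite{BR16}, in the infinite volume limit, belong to it. We put $i\hbar=1$. The letters $C,c$ denote positive constants that may change from line to line.

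\subsection{Fields}

Let $\F$ be the bosonic Fock space over $L^2(0,\infty)$, with vacuum $|0\rangle$ and annihilation operators $\mathsf a(k)$. For $k>0$ put $p_k=\sqrt k\,\mathsf a(k)$ and $p_{-k}=p_k^*$, and put $p_0=0$. Then $[p_k,p_l]=k\,\delta(k+l)$. The boson and the momentum are
$$
u(x)=\int_\R p_ke^{ikx}dk,\qquad P=\int_0^\infty p_{-k}p_k\,dk.
$$
Let $\F_M$ be the spectral subspace $P\le M$. \emph{Unless stated otherwise, operators are compressed to $\F_M$}, where $M$ is fixed and arbitrary.

For $a\in\mathbb C^n$ let $|a|=\sum|a_i|$, and let $B_{r,\kappa}=\{a:|\Re a|<r,\ |\Im a|<\kappa\}$. A \emph{field} $f$ is a sequence of symmetric analytic functions $f^{(n)}$ on $\R^n$, $n\ge1$, called its \emph{symbols}, such that for every $r$ there is $\kappa>0$ for which they extend holomorphically to $B_{r,\kappa}$ and
$$
|f|_{r,\kappa}:=\sup_n\ r^n\,n!^{-3/2}\sup_{B_{r,\kappa}}|f^{(n)}|<\infty .
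$$
A sequence of fields converges if for every $r$ it converges in one of the norms $|\cdot|_{r,\kappa}$. A field stands for the expression
$$
f(x)=\sum_{n\ge1}\frac1{n!}\int_{\R^n}f^{(n)}(a)\,{:}p_{a_1}\cdots p_{a_n}{:}\,e^{ix\sum a_i}da=\int_\R f_ke^{ikx}dk .
$$
It is \emph{real} if $f^{(n)}(-a)=\overline{f^{(n)}(a)}$ for real $a$. It has \emph{order at least $m$} if $f^{(n)}(a)=O(|a|^{m-n})$ at the origin for all $n$.

Our test functions form the Banach algebra $\T=\R\oplus H^1(\R;\R)$. We write $F(x)=\int e^{-ikx}\widehat F(k)dk$, so $\widehat F$ may contain a multiple of $\delta$. We call $F$ \emph{band-limited} if $\widehat F$ has compact support. Put
$$
f[F]=\int F(x)f(x)\frac{dx}{2\pi}=\int\widehat F(k)f_k\,dk,\qquad \overline f=f[1],\qquad F_R(x)=F(x/R).
$$
The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:bounds}
There is $r=r(M)$ such that the following hold with $C=C(M,\kappa)|f|_{r,\kappa}$.
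\begin{enumerate}
\item[1.] $\big(\int_0^\infty\|f_k\Psi\|^2dk\big)^{1/2}\le C\|\Psi\|$, $\ \|f(0)\|\le C$ and $\|f[F]\|\le C\|F\|$.
\item[2.] If $f$ has order at least $2$, then $\big(\int_0^\eta\|f_k\Psi\|^2dk\big)^{1/2}\le C\sqrt\eta\,\|\Psi\|$, and $\|f[F_R]\|\le C\|F\|$ for all $R\ge1$. Moreover $f[F_R]\to F(0)\overline f$ strongly as $R\to\infty$.
\item[3.] If $f$ is real of order at least $3$, then $\pm\overline f\le CP^2$.
\end{enumerate}
\end{lemma}

Negative modes are understood as adjoints of positive ones. In particular $\int_0^\infty f_{-k}g_k\,dk$ is a bounded operator for any two fields.

\begin{lemma}\label{lem:positivity}
Let $f$ be the sum of a real multiple of $u^2$ and a real field of order at least $3$. Suppose that $\overline f\ge0$ on $\F_{2M}$. If $F\in\T$ is nonnegative, then $f[F_R]\ge-o(1)$ on $\F_M$ as $R\to\infty$.
\end{lemma}

For $I\subset\{1,\ldots,n\}$ put $A_I=(a_i)_{i\in I}$ and $a_I=\sum_{i\in I}a_i$. By Wick's theorem, the $[f_k,\overline g]$ are the modes of the expression with symbols
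\begin{equation}\label{eq:wick}
\sum_{I\sqcup J}\sum_{l\ge1}\frac{a_J^{2l-1}}{l!}\int_{b_i\ge0,\ \sum b_i=1}b_1\cdots b_l\,f^{(|I|+l)}(A_I,a_Jb)\,g^{(|J|+l)}(A_J,-a_Jb)\,db_1\cdots db_{l-1}.
\end{equation}
Suppose that one of $f,g$ has finitely many nonzero symbols. Then the number of terms is polynomial in $n$, the indices of the symbols of the other field differ from $n$ by a bounded amount, and all arguments lie in $B_{2r,2\kappa}$ when $a\in B_{r,\kappa}$. So \eqref{eq:wick} is a field which depends continuously on the other field. Division by $k=\sum a_i$, for fields whose symbols vanish at $k=0$, is also continuous, by the maximum principle in $a_1$.

\subsection{Hamiltonian densities}

Fix real numbers $\sigma,\mu$ with $\sigma\mu\le0$. In the notation of \cite{BR16} we have $\sigma=-\varepsilon^2$, and $\mu$ is the ILW parameter. The KdV case is $\mu=0$. Let $\Lambda(y)=1+y\lambda_1+\ldots+y^g\lambda_g$ be the Chern polynomial of the Hodge bundle, and let $\Lambda_s=\Lambda(s\sigma)\Lambda(s\mu)$. The auxiliary parameter $s$ joins the free theory, $s=0$, to the theory we study, $s=1$.

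The integral of a tautological class over the double ramification cycle $DR_g(a)$ is an even polynomial in $a$ of degree at most $2g$ \cite[Proposition B.1]{BR16}. Denote by $\int^{\rm top}$ its part of degree $2g$. This is the part that survives when the length of the circle tends to infinity. Number the marked points from $0$, put $G_{-1}=u$, and for $d,q\ge0$ define formal symbols by
$$
G_d^{(n)}(a)=\sum_g\int^{\rm top}_{DR_g(-\sum a_i,\,a)}\Lambda_s\psi_0^d,\qquad
\Omega_{d,q}^{(n)}(a)=\sum_g\int^{\rm top}_{DR_g(-\sum a_i,\,a,\,0)}\Lambda_s\psi_0^d\psi_{n+1}^q .
$$
For dimension reasons, $G_d$ has order at least $d+2$, and $G_d^{(n)}=0$ for $n>d+2$. The same holds for $\Omega_{d,q}$ with $d+q+1$ in place of $d+2$.

On the circle, the commutator is given by Riemann sums for the integrals \eqref{eq:wick}, and in top degree these sums equal the integrals. So we may take top degree parts in the commutativity theorem, the main lemma and the recursion of \cite[Section 2]{BR16}. This gives, for $d,q\ge0$,
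\begin{gather}
[\oG_d,\oG_q]=0,\qquad [(G_{d-1})_k,\oG_q]=k\,(\Omega_{d,q})_k,\qquad \oOm_{d,q}=\oOm_{q,d},\label{eq:basic}\\
\Omega_{d,1}^{(n)}=\Big(n-1+\sum a_i\d_{a_i}\Big)G_d^{(n)}=(d+1+s\d_s)G_d^{(n)}.\label{eq:dilaton}
\end{gather}
By \cite[Sections 2.4 and 3.2]{BR16} we have $\oG_0=P$ and
\begin{equation}\label{eq:H}
\oG_1=\int\frac{{:}u^3{:}}6\,\frac{dx}{2\pi}+\int_0^\infty\frac{\omega(sk)}{s^2}\,\mathsf a^*(k)\mathsf a(k)\,dk,\qquad
\omega(k)=\frac{\sigma+\mu}{\Delta^2}\,k\Big(\frac{\Delta k}2\coth\frac{\Delta k}2-1\Big),
\end{equation}
where $\Delta=\sqrt{-\sigma\mu}$. For $\mu=0$ this means $\omega(k)=\sigma k^3/12$.

\begin{lemma}\label{lem:crude}
For every $r$ there are $\kappa,C>0$ such that all $G_d^{(n)}$ converge near $a=0$, extend holomorphically to $a\in B_{r,\kappa}$, $|\Re s|<3$, $|\Im s|<\kappa$, and satisfy there
$$
|G_d^{(n)}(a)|\le n!\,\frac{C^{d+2}}{(d+1)!}.
$$
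\end{lemma}

\begin{proof}
Put $Y_d(a)=a_1\cdots a_nG_d^{(n)}(a)$. Equations \eqref{eq:basic}--\eqref{eq:H} give
\begin{multline*}
\Big(\sum a_i\Big)\Big(\sum a_i\d_{a_i}-1\Big)Y_{d+1}(a)=\sum_i\frac{\omega(sa_i)}{s^2}Y_d(a)+\sum_{i<j}a_ia_jY_d(a_i+a_j,\ldots)\\
+\frac12\sum_ia_i^2\int_0^1Y_d\big(ba_i,(1-b)a_i,\ldots\big)db,
\end{multline*}
where the dots stand for the remaining variables. Take $\kappa$ so small that $\omega(sa_i)/s^2$ is holomorphic and $O(|a_i|^2)$ on our domain. The sets $B_{r,\kappa}$ are convex and stable under the merging and splitting of variables above. So if $Y_d$ is holomorphic, the right-hand side is too. It is divisible by $\sum a_i$ as a power series, hence as a function. If $Z$ is the quotient, then $Y_{d+1}(a)=\int_0^1b^{-2}Z(ba)db$. This proves the extension by induction.

The cone $|\sum a_i|\ge c|a|$, with $c=\kappa/(8r+8\kappa)$, is stable under merging, splitting and scaling. The absolute values of the coefficients on the right-hand side add up to at most $C|a|^2$. Starting from $Y_{-1}(a_1)=a_1$, we obtain by induction
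$$
|Y_d(a)|\le \frac{C^{d+1}|a|^{d+2}}{(d+1)!}\qquad\text{on this cone.}
$$
If $|\sum a_i|<\kappa/8$, apply the maximum principle in $a_1$ on a circle of radius $\kappa/4$. This gives $|Y_d|\le C^{d+2}/(d+1)!$ on all of $B_{r-\kappa,\kappa/2}$. Next apply it on circles of radius $\kappa/(8n)$ in those variables with $|a_i|<\kappa/(16n)$. This allows us to divide by $a_1\cdots a_n$, on a smaller domain, at the cost of a factor $(Cn)^n$. Since $n\le d+2$ and $r$ is arbitrary, the lemma follows.
\end{proof}

Thus $G_d$ and $\Omega_{d,q}$ are fields, real for real $s$, and \eqref{eq:basic}, \eqref{eq:dilaton} hold for them by analytic continuation. The $\oG_d$ preserve each $\F_M$ and are bounded on it. So they define strongly commuting self-adjoint operators on $\F$.

\section{Resummation of the densities}\label{sec:resum}

In this section we attach a conserved density to every real-analytic function. We use the series
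$$
E(z)=\sum_{d\ge-1}z^{d+1}G_d .
$$
By Lemma~\ref{lem:crude} it is a field for each $z\in\mathbb C$, and on the domain of that lemma
\begin{equation}\label{eq:crude}
|E^{(n)}(z;a)|\le C\,n!\,e^{C|z|}.
\end{equation}

\subsection{Main Lemma}

\begin{lemma}\label{lem:main}
For real $s$ and $\nu$ there is a unitary operator $U$, commuting with $P$ and independent of $k$, such that
$$
E_k(i\nu k)=U^{-1}p_kU.
$$
Here the left-hand side is the mode of the field with symbols $E^{(n)}(i\nu\sum a_j;a)$.
\end{lemma}

\begin{proof}
After rescaling $\sigma$ and $\mu$, it is enough to treat $s=1$. By \eqref{eq:basic} and \eqref{eq:dilaton},
$$
k\,(z\d_z+s\d_s)E_k(z)=z\,[E_k(z),\oG_1].
$$
Let $Z_k(s)$ be $E_k(i\nu sk)$, taken at the parameter $s$. Then $\d_sZ_k=i\nu[Z_k,\oG_1(s)]$ and $Z_k(0)=p_k$. The operator $\oG_1(s)$ is bounded, self-adjoint and norm continuous in $s$. So the equation $\d_sU=i\nu U\oG_1(s)$, $U(0)=1$, has a unitary solution, and $UZ_kU^{-1}$ does not depend on $s$.
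\end{proof}

\begin{corollary}\label{cor:average}
Let $s$ be real, let $\Psi,\Psi'\in\F_M$ be unit vectors, and let $\phi(k,t)=\langle\Psi',E_k(it)\Psi\rangle$. Then for all $T,K>0$
$$
\int_{-T}^T\int_\R\frac{|\phi(k,t)|}{1+k^2/K^2}\,dk\,dt\le C(M)\,T\sqrt K .
$$
\end{corollary}

\begin{proof}
Since $\int_0^\infty\|p_kU\Psi\|^2dk=\langle\Psi,P\Psi\rangle$, the lemma gives $\int_\R|\phi(k,\nu k)|^2dk\le2M$. Substitute $t=\nu k$ and apply the Cauchy--Schwarz inequality in $k$. The integral is then at most $C\int_\R\min(K,T/|\nu|)^{3/2}d\nu$, which is $CT\sqrt K$.
\end{proof}

\subsection{Growth of the generating series}

Let $\cO$ be the space of real-analytic functions $\R\to\R$. A sequence converges in $\cO$ if it converges uniformly on a complex neighbourhood of each compact interval. Polynomials are dense by Runge's theorem. Put $h_d(\theta)=\theta^d/d!$, and define $G(h)$ for polynomials $h$ by linearity and $G(h_d)=G_d$.

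\begin{proposition}\label{prop:growth}
For every $r$ there is $\Theta$ with the following property. For every $\epsilon>0$ there are $\kappa,C>0$ such that
\begin{equation}\label{eq:growth}
|E(z)|_{r,\kappa}\le Ce^{\Theta|\Re z|+\epsilon|\Im z|},\qquad z\in\mathbb C,\quad \operatorname{dist}(s,[0,1])<\kappa .
\end{equation}
The map $h\mapsto G(h)$ extends continuously from $\cO$ to fields. In each of the corresponding norms, $G(h)$ is holomorphic in $s$ near $[0,1]$.
\end{proposition}

\begin{proof}
\emph{Step 1: an operator bound.} Let $s\in[-2,2]$ and $b(t)=\int\phi(k,t)dk=\langle\Psi',E(it)|_{x=0}\Psi\rangle$. The function $B(t)=t^{-1}\int_0^tb$ is entire of exponential type at most $C$ by \eqref{eq:crude}. It is bounded by $C$ on $\R$, by Corollary~\ref{cor:average} with $K=M$. Bernstein's inequality gives $|B'|\le C$ on $\R$. Since $b=B+tB'$, we get
\begin{equation}\label{eq:linear}
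\big\|E(it)|_{x=0}\big\|\le C(1+|t|),\qquad t\in\R .
\end{equation}

\emph{Step 2: symbols at real points.} Let $a^*\in\R^n$ with $|a^*|\le r$. Let $L_i$ be the interval of length $1/n$ that starts at $a_i^*$ and points away from $0$. Let $\pi_{i,m}$, $m\ge0$, be the orthonormal polynomials on $L_i$ for the weight $|a-a_i^*|$. They are rescaled Jacobi polynomials, and $|\pi_{i,m}(a_i^*)|=\sqrt2\,n\,(m+1)^{3/2}$. Expand
$$
E^{(n)}(it;a)=\sum_{m\in\mathbb Z_{\ge0}^n}e_m\prod_i\pi_{i,m_i}(a_i),\qquad a\in\prod_iL_i .
$$
We estimate $e_m$ in two ways. The operator $X_i=\int_{L_i}\pi_{i,m_i}(a)|a-a_i^*|\,p_{-a}\,da/a$ creates or annihilates a one-particle vector of norm at most $1$, because $|a-a_i^*|\le|a|$. The number $e_m$ is the vacuum expectation of $[\ldots[E(it)|_{x=0},X_1],\ldots,X_n]$. Expanding the commutators and using \eqref{eq:linear} with $M=r+1$, we find
$$
|e_m|\le C\,2^n\sqrt{n!}\,(1+|t|).
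$$
On the other hand, a function that is holomorphic and bounded by $1$ within distance $\kappa/n$ of $L_i$ differs on $L_i$ by at most $Ce^{-cm}$ from a polynomial of degree less than $m$. So its $m$-th coefficient is at most $Cn^{-1}e^{-cm}$. Using this in each variable, together with \eqref{eq:crude}, we find
$$
|e_m|\le C^ne^{C|t|-c\sum m_i}.
$$
Take the geometric mean of the two bounds with weights $1-\epsilon$ and $\epsilon$, and sum over $m$. This gives $|E^{(n)}(it;a^*)|\le C_\epsilon^n\,n!^{3/2}e^{C\epsilon|t|}$. A second such mean, with \eqref{eq:crude}, replaces $n!^{3/2}$ by $n!^{3/2-\epsilon/2}$, which absorbs any exponential in $n$. After renaming $\epsilon$,
\begin{equation}\label{eq:realpoints}
r^nn!^{-3/2}|E^{(n)}(it;a^*)|\le C_\epsilon e^{\epsilon|t|}\qquad\text{for all }n .
\end{equation}

\emph{Step 3: complex points.} Let $a\in B_{r,\kappa}$ and $\operatorname{dist}(s,[0,1])<\kappa$. Restrict $r^nn!^{-3/2}E^{(n)}(it)$ to the points $\Re(a,s)+\zeta\Im(a,s)/\kappa$, with $\zeta$ in a small disc that does not depend on $\kappa$. We have the bound \eqref{eq:crude} on the disc and the bound \eqref{eq:realpoints} on its real diameter, both used with $r+1$. In the upper half-disc, the arc has harmonic measure $O(\kappa)$ at $\zeta=i\kappa$. Hence $|E(it)|_{r,\kappa}\le Ce^{(\epsilon+C\kappa)|t|}$. Now \eqref{eq:growth} follows from \eqref{eq:crude} and the Phragm\'en--Lindel\"of principle in each quadrant.

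Finally, \eqref{eq:growth} shows that the Laplace transform $\sum_{d\ge0}d!\,G_d\,\theta^{-d-1}$ of $(E(z)-u)/z$ is holomorphic outside the rectangle $|\Re\theta|\le\Theta$, $|\Im\theta|\le\epsilon$. For a polynomial $h$, the field $G(h)$ is the integral of this transform against $h(\theta)d\theta/2\pi i$ around the rectangle. The same integral gives the required extension.
\end{proof}

\section{Transport of the conserved densities}\label{sec:transport}

In this section we compute the evolution of the densities on large scales. The parameter $s$ is any number in $[0,1]$.

\subsection{Rapidities}

Let $\ell(y)=\frac12\coth\frac y2-\frac1y$. This function is odd and increasing, and $|\ell|<\frac12$. Put
$$
h_*(\theta)=1-\ell(s\sigma\theta)-\ell(s\mu\theta)=1-\sum_{m\ \rm odd}c_mh_m(\theta),\qquad c_m=\frac{B_{m+1}}{m+1}(\sigma^m+\mu^m)s^m,
$$
where $B_m$ are the Bernoulli numbers and the series is the Taylor series at $0$. Since $\sigma\mu\le0$, we have $\frac12<h_*<\frac32$ on $\R$. Write $(f*g)(\theta)=\int_0^\theta f(\theta-\theta')g(\theta')d\theta'$ and define
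\begin{equation}\label{eq:w}
\rho=\sum_{n\ge0}\frac1{n!}\ 1*\Big(\frac{h_*-1}\theta\Big)^{*n},\qquad w_d=h_d*\rho,\qquad v_q=\frac{dw_q}{dw_0}=\frac{w_{q-1}}\rho\quad(q\ge1).
\end{equation}
The function $\rho$ is holomorphic in a strip around $\R$. Multiplication by $\theta$ is a derivation of the convolution product, so
\begin{equation}\label{eq:volterra}
\theta\rho=h_**\rho,\qquad\rho(0)=1 .
\end{equation}
Evaluating this at a zero of $\rho$ nearest to the origin shows that there is none, so $\rho>0$ on $\R$. It also gives $\frac12\le\theta w_0'/w_0\le\frac32$. Hence $w_0$ is an analytic diffeomorphism of $\R$.

Let $\cO_0\subset\cO$ consist of the functions vanishing at $0$. The map $h\mapsto\varphi=h*\rho$ is a bijection $\cO\to\cO_0$, continuous in both directions, because the Volterra equation $\varphi'=h+h*\rho'$ is solved by its Neumann series. We put
$$
Q_\varphi=G(h),\qquad\varphi=h*\rho .
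$$
Thus $Q_{w_d}=G_d$. The field $Q_\varphi$ has order at least $2$, and at least $3$ if $\varphi'(0)=0$.

If one of $h,g\in\cO$ is a polynomial, we define the \emph{current} $\Omega(h,g)$ by
$$
[G(h)_k,\oG(1*g)]=k\,\Omega(h,g)_k .
$$
We have $\Omega(h_a,h_b)=\Omega_{a+1,b+1}$. By continuity, $\Omega(h,g)$ is a real field of order at least $3$, and $\oOm(h,g)=\oOm(g,h)$.

\subsection{A consequence of Mumford's formula}

We need two known facts. Mumford's formula \cite{Mum83} for the Chern character of the Hodge bundle is equivalent to
\begin{equation}\label{eq:mumford}
s\d_s\Lambda_s=\Lambda_s\sum_{m\ \rm odd}c_m\Big(\kappa_m-\sum_i\psi_i^m+\frac12\sum_{gl}gl_*\sum_{j=0}^{m-1}(-1)^j\psi^j\psi'^{\,m-1-j}\Big).
\end{equation}
Here $gl$ runs over the gluing maps with one node and ordered branches, and $\psi,\psi'$ are the psi-classes at the branches.

The second fact describes $gl^*DR_g(a)$; see \cite[Appendix B.2]{BR16}, and also \cite{Spe25}. For a separating node it is $DR_{g_1}(A_I,-a_I)\otimes DR_{g_2}(A_J,-a_J)$. For a nonseparating node it is given by Zvonkine's formula \cite[(B.6)]{BR16}:
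\begin{equation}\label{eq:loop}
gl^*DR_g(a)=\sum\frac{b_1\cdots b_l}{l!}\,DR_{g_1}(A_I,-k,-b_1,\ldots,-b_l)\boxtimes DR_{g_2}(A_J,k,b_1,\ldots,b_l).
\end{equation}
The sum is over $I\sqcup J$ with $a_I>0$, over $l\ge1$ and $g_1+g_2+l=g$, over integers $b_i\ge1$ and $k\ge0$ with $k+\sum b_i=a_I$, and over the two ways to identify the points of multiplicity $\mp k$ with the branches. Terms with $k=0$ have weight $\frac12$. The symbol $\boxtimes$ glues the points of multiplicity $\mp b_i$.

\begin{proposition}\label{prop:mumford}
For $q\ge1$, the operator $\oOm(h_*,h_{q-1})-\oQ_{\theta w_{q-1}}$ is a norm limit of commutators $[\oG_q,X]$ with $X$ bounded on $\F_M$.
\end{proposition}

\begin{proof}
We first claim that, as power series in $s$,
\begin{gather}
s\d_s\oG_q=\sum_{m\ \rm odd}c_m\big(\oOm_{m+1,q}-\oG_{q+m}+N_m\big),\label{eq:flow}\\
N_m=\sum_{j=0}^m(-1)^j\int_0^\infty\Big((\Omega_{j,q})_{-k}(G_{m-1-j})_k+(G_{m-1-j})_{-k}(\Omega_{j,q})_k\Big)dk .\notag
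\end{gather}
To see this, multiply \eqref{eq:mumford} by $\psi_0^q$ and integrate over $DR_g(0,a)$. The class $\kappa_m$ is the push-forward of $\psi^{m+1}$ at a new point of multiplicity $0$, so it gives $\oOm_{m+1,q}$. The class $-\psi_0^m$ gives $-\oG_{q+m}$. The other classes $-\psi_i^m$ give the term $j=m$ of $N_m$.

The boundary sum is symmetric in the two branches, since $m-1$ is even. We cancel the factor $\frac12$ by placing $\psi^j$ on the component that carries the point $0$. The class $\Lambda_s$ restricts to the product of the same classes on the components. So this component contributes a symbol of $\Omega_{j,q}$, and the other contributes a symbol of $G_{m-1-j}$. In top degree the sums in \eqref{eq:loop} become integrals. The $I$-side is then a mode $k>0$, which creates the momenta $b_i$, and the $J$-side is a mode $-k$, which absorbs them. With the weight $b_1\cdots b_l/l!$, this is the term of $N_m$ with $l$ Wick contractions. Separating nodes give $l=0$. The two products in $N_m$ correspond to $0\in J$ and $0\in I$. This proves \eqref{eq:flow}.

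Next, put $J(z)=\sum_{j\ge0}z^j\Omega_{j,q}$, so that $[E_k(z),\oG_q]=kJ_k(z)$. Then $J(z)$ has order at least $2$ and satisfies \eqref{eq:growth}. For odd $m$, the operator $N_m$ is the coefficient of $z^m$ in
\begin{equation}\label{eq:W}
W(z)=\int_0^\infty\big(J_{-k}(-z)E_k(z)-E_{-k}(-z)J_k(z)\big)dk=\lim_{\eta\to0}\Big[\oG_q,\int_\eta^\infty E_{-k}(-z)E_k(z)\frac{dk}k\Big].
\end{equation}
The limit holds in norm, because the part $k<\eta$ of the first integral is $O(\sqrt\eta)$ by Lemma~\ref{lem:bounds}.

By \eqref{eq:dilaton} we have $s\d_s\oG_q=\oOm_{1,q}-(q+1)\oG_q$. By \eqref{eq:volterra} we have $\theta w_{q-1}=(qh_q+h_{q-1}*h_*)*\rho$, and the function in brackets has the Taylor series $(q+1)h_q-\sum c_mh_{q+m}$. Recall also that $\frac{B_{2j}}{2j}=2(-1)^{j-1}\int_0^\infty\frac{t^{2j-1}dt}{e^{2\pi t}-1}$. Therefore \eqref{eq:flow} takes the form
\begin{equation}\label{eq:resummed}
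\oOm(h_*,h_{q-1})-\oQ_{\theta w_{q-1}}=\sum_{\nu=\sigma,\mu}\frac1i\int_0^\infty\frac{W(is\nu t)-W(-is\nu t)}{e^{2\pi t}-1}\,dt .
\end{equation}
For small $|s|$ this is an equality of operators, since $|c_m|\le m!\,(C|s|)^m$, while the operators multiplying $c_m$ have norm at most $C^m/m!$. By Proposition~\ref{prop:growth}, both sides are holomorphic in $s$ on a neighbourhood of $[0,1]$. So \eqref{eq:resummed} holds on all of $[0,1]$, and \eqref{eq:W} finishes the proof.
\end{proof}

\begin{remark}
Here is a check of \eqref{eq:flow} for $q=1$, to first order in $s$. At $s=0$ the operators $\oOm_{2,1}-\oG_2$ and $N_1$ have the densities $\frac1{12}u^4+\frac1{12}u_x^2$ and $-\frac1{12}u^4+\frac5{12}u_x^2$. Their sum times $c_1$ is $\frac{s(\sigma+\mu)}{24}u_x^2$, in agreement with \eqref{eq:H}.
\end{remark}

\subsection{The transport equation}

Let $\mathcal E$ be the Banach space of bounded families $(A_R)_{R\ge1}$ of operators on $\F_M$, modulo those that tend to $0$, with the norm $\limsup_{R\to\infty}\|A_R\|$. For $\varphi\in\cO_0$ and band-limited $F$, let $\langle\varphi,F\rangle\in\mathcal E$ be the class of $Q_\varphi[F_R]$. It depends continuously on $\varphi$ and $F$.

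Each $K=\oG(h)$ defines a group of isometries $\Phi^K_\tau A_R=e^{i\tau RK}A_Re^{-i\tau RK}$ of $\mathcal E$, and these groups commute. The generator, defined wherever the norm derivative at $\tau=0$ exists, is a closed operator. We call it $D_q$ for $K=\oG_q$ and $D_*$ for $K=\oG(1*h_*)$. If $[f_k,K]=k\,j_k$, then for each $R$
\begin{equation}\label{eq:continuity}
\frac d{d\tau}\Phi^K_\tau f[F_R]=\Phi^K_\tau\,j[(F')_R].
\end{equation}

\begin{proposition}\label{prop:transport}
For all $q\ge1$, $\varphi\in\cO_0$ and band-limited $F$ we have
\begin{equation}\label{eq:transport}
D_q\langle\varphi,F\rangle=\langle v_q\varphi,F'\rangle .
\end{equation}
\end{proposition}

\begin{proof}
We first prove the two special identities
\begin{equation}\label{eq:two}
D_q\langle\theta\rho,F\rangle=\langle\theta w_{q-1},F'\rangle,\qquad D_*\langle w_{q-1},F\rangle=\langle\theta w_{q-1},F'\rangle .
\end{equation}
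Denote by $K$ and $\varphi$ the Hamiltonian and the function on the left-hand side of either one. The current $j$ of $Q_\varphi$ is $\Omega(h_*,h_{q-1})$ in the first case and $\Omega(h_{q-1},h_*)$ in the second. In both cases $y=j-Q_{\theta w_{q-1}}$ is real of order at least $3$, and $\overline y$ is the operator of Proposition~\ref{prop:mumford}.

Let $\mathsf A_TX=\frac1T\int_0^Te^{it\oG_q}Xe^{-it\oG_q}dt$. That proposition, applied on $\F_{2M}$, gives $\|\mathsf A_T\overline y\|\to0$ as $T\to\infty$. Also $\pm\mathsf A_T\overline y\le CP^2$, and $\mathsf A_T\overline y$ commutes with $P$. Hence $\pm\mathsf A_T\overline y\le\epsilon_TP$ on $\F_{2M}$, with $\epsilon_T\to0$. We claim that
\begin{equation}\label{eq:small}
\limsup_{R\to\infty}\big\|\mathsf A_T\,y[(F')_R]\big\|\le C\epsilon_T,
\end{equation}
with $C$ independent of $T$. Indeed, suppose that $f$ is real of order at least $3$ and $\pm\overline f\le\epsilon P$ on $\F_{2M}$. Apply Lemma~\ref{lem:positivity} to $\epsilon G_0\pm f$, writing $F'$ as a difference of nonnegative elements of $\T$. We get $\limsup\|f[(F')_R]\|\le C\epsilon$, with $C$ independent of $f$. Now $\mathsf A_T$ is the norm limit of its Taylor polynomials in the bounded map $i[\oG_q,\cdot\,]$. They commute with multiplication by functions of $P$, and they send $y$ to real fields of order at least $3$. Applying the last estimate to these fields gives \eqref{eq:small}.

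By \eqref{eq:continuity},
$$
Z_R:=\Phi^K_\tau Q_\varphi[F_R]-Q_\varphi[F_R]-\int_0^\tau\Phi^K_{\tau'}Q_{\theta w_{q-1}}[(F')_R]\,d\tau'=\int_0^\tau\Phi^K_{\tau'}\,y[(F')_R]\,d\tau'.
$$
The first expression involves only conserved densities, so $\|[\oG_q,Z_R]\|=O(1/R)$. Thus $\mathsf A_TZ=Z$ in $\mathcal E$ for each $T$. The second expression and \eqref{eq:small} now give $Z=0$. The integrand in the first expression is equicontinuous in $\tau'$. This follows from \eqref{eq:continuity} for the fields $G(h)$ with polynomial $h$, and by approximation in general. Differentiating at $\tau=0$ proves \eqref{eq:two}.

The $w_{q-1}$ span a dense subspace of $\cO_0$ and $D_*$ is closed. So the second identity in \eqref{eq:two} gives
$$
D_*\langle\varphi,F\rangle=\langle\theta\varphi,F'\rangle\qquad\text{for all }\varphi\in\cO_0 .
$$
Suppose that \eqref{eq:transport} holds for some $\varphi$ and all $F$. Apply the closed operator $D_q$ to the difference quotients that define $D_*\langle\varphi,F\rangle$. Since the groups commute, we obtain
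$$
D_q\langle\theta\varphi,F'\rangle=D_*\langle v_q\varphi,F'\rangle=\langle v_q\theta\varphi,F''\rangle .
$$
Every band-limited function in $H^1$ is a limit in $H^2$ of derivatives of band-limited functions, and \eqref{eq:transport} is trivial for constant $F$. So \eqref{eq:transport} holds for $\theta\varphi$. By \eqref{eq:two} it holds for $\theta\rho$, hence for all $\theta^n\rho$ with $n\ge1$. These functions span a dense subspace of $\cO_0$, because $\rho>0$. The proposition is proved.
\end{proof}

\begin{corollary}\label{cor:limit}
For $q\ge1$, $\varphi\in\cO_0$ and band-limited $F$ we have, strongly on $\F_M$,
$$
\lim_{t\to\pm\infty}e^{it\oG_q}\,Q_\varphi[F(x/t)]\,e^{-it\oG_q}=\oQ_{\varphi\,F(v_q)} .
$$
\end{corollary}

\begin{proof}
The element $D_q^n\langle\varphi,F\rangle=\langle v_q^n\varphi,\d^nF\rangle$ is represented by operators of norm at most $C^n$. Taylor's formula at $\tau=\pm1$ gives
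$$
\Big\|e^{\pm iR\oG_q}Q_\varphi[F_R]e^{\mp iR\oG_q}-\sum_{n\ge0}\frac{(\pm1)^n}{n!}Q_{v_q^n\varphi}[(\d^nF)_R]\Big\|\to0 .
$$
By Lemma~\ref{lem:bounds}, the sum tends strongly to $\oQ_{\varphi F(\pm v_q)}$. For $t\to-\infty$, apply this to $F(-x)$.
\end{proof}

\section{Joint spectrum and soliton resolution}\label{sec:spectrum}

In this section we identify the operators $\oQ_\varphi$. Let $\mathfrak X$ be the set of finite or countable multisets $\{\theta_i\}$ of nonzero real numbers with $\sum|\theta_i|<\infty$. Positive elements are called particles and negative ones holes. We list each kind by decreasing absolute value, which gives $\mathfrak X$ a Borel structure.

\begin{theorem}\label{thm:main}
Let $\sigma\mu\le0$ and $s=1$, and let $w_d,v_q$ be the functions \eqref{eq:w}.
\begin{enumerate}
\item[1.] There is a unique projection-valued measure on $\mathfrak X$, acting in $\F$, such that
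$$
\oG_d=\sum_i\sgn(\theta_i)\,w_d(\theta_i),\qquad d\ge0 .
$$
The joint spectrum of the $\oG_d$ is the closure of the set of all such values.
\item[2.] For all $d\ge0$, $q\ge1$, $F\in\T$ and $M>0$ we have, strongly on $\F_M$,
$$
\lim_{t\to\pm\infty}e^{it\oG_q}\left(\int F(x/t)\,G_d(x)\frac{dx}{2\pi}\right)e^{-it\oG_q}=\sum_iF\big(v_q(\theta_i)\big)\sgn(\theta_i)\,w_d(\theta_i).
$$
\end{enumerate}
\end{theorem}

For band-limited $F$ the compression to $\F_M$ plays no role, because the operator maps $\F_M$ into $\F_{M+1}$ for large $|t|$. Since the convergence is strong, all products of these observables converge too.

\subsection{Averages of currents}

For $q\ge1$ put $y_q=\Omega_{1,q}-Q_{w_0v_q}$. This is a real field of order at least $3$.

\begin{lemma}\label{lem:state}
Let $\mathcal A$ be the unital $C^*$-algebra generated by the $\oG_d$ on $\F_M$. Every character $\chi$ of $\mathcal A$ extends to a state $\varpi$ on the algebra of all bounded operators such that $\varpi(\overline y_q)=0$ for all $q\ge1$.
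\end{lemma}

\begin{proof}
Fix $N$ and a unit vector $\Psi\in\F_M$. Let $\varpi_T$ be the average of the vector states of $e^{-i\sum_{j=1}^Nt_j\oG_j}\Psi$ over $t\in[0,T]^N$. We claim that $\varpi_T(\overline y_q)\to0$ as $T\to\infty$, for $q\le N$.

Compare \eqref{eq:continuity} for $f=G_0$ with \eqref{eq:transport} for $\varphi=w_0$. For fixed $\tau>0$ we get $\|\mathsf A_{\tau R}\,y_q[F_R]\|\to0$ when $F$ is the derivative of a band-limited function, and so for all $F\in H^1$. Choose a band-limited $F\in H^1$ with $0\le F\le1=F(0)$. Then $\varpi_{\tau R}(y_q[F_R])\to0$. By Lemmas~\ref{lem:bounds} and~\ref{lem:positivity},
$$
\pm y_q[1-F_R]\le C\,G_0[1-F_R]+o(1).
$$
Now $\langle\Psi,G_0[1-F_R]\Psi\rangle\to0$ and $\|[\oG_j,G_0[1-F_R]]\|\le C/R$. Hence $\limsup_R|\varpi_{\tau R}(\overline y_q)|\le C\tau$. The left-hand side does not depend on $\tau$, and the claim follows.

Choose $\Psi$ with $\|(\oG_d-\chi(\oG_d))\Psi\|\le1/N$ for $d\le N$. Then choose $T$ with $|\varpi_T(\overline y_q)|\le1/N$ for $q\le N$. Any weak-$*$ limit point of these states, as $N\to\infty$, has the required properties.
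\end{proof}

\subsection{Deformation to free fermions}

Let $\mathbb T_M$ be the set of triples $(\alpha,\beta,\gamma)$, where $\alpha$ and $\beta$ are nonincreasing sequences of nonnegative numbers, $\gamma\ge0$, and $\sum\alpha_i+\sum\beta_i+\gamma\le M$. This is a part of the Thoma cone; see for example \cite{BO13}. It is compact for the convergence of the $\alpha_i$, the $\beta_i$ and the total sum, and finite configurations with $\gamma=0$ are dense. The functions
\begin{equation}\label{eq:thoma}
\sum_i\alpha_i^n-\sum_i(-\beta_i)^n+\gamma\,\delta_{n,1},\qquad n\ge1,
\end{equation}
are continuous and separate its points.

\begin{proposition}\label{prop:iso}
For every $s\in[0,1]$, the joint spectrum of the operators $I_n=\oQ_{w_0^n}$, $n\ge1$, on $\F_M$ is the image of $\mathbb T_M$ under \eqref{eq:thoma}.
\end{proposition}

\begin{proof}
Let first $s=0$, so that $\rho=1$ and $I_n=n!\,\oG_{n-1}$. The boson--fermion correspondence on the line \cite{Pog01,Pog03} identifies $\F$ with the charge zero space of a free fermion $\xi_\theta$, $\theta\in\R$, whose negative modes are filled. Under it
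$$
p_k=\int{:}\xi^*_{\theta-k/2}\,\xi_{\theta+k/2}{:}\,d\theta,\qquad\oG_1=\int\frac{\theta^2}2\,{:}\xi_\theta^*\xi_\theta{:}\,d\theta .
$$
The recursion $k(d+2)(G_{d+1})_k=[(G_d)_k,\oG_1]$ then gives $(G_d)_k=\int h_{d+1}(\theta)\,{:}\xi^*_{\theta-k/2}\,\xi_{\theta+k/2}{:}\,d\theta$. So $I_n$ acts by \eqref{eq:thoma}, with $\gamma=0$, on particles of momenta $\alpha_i$ and holes of momenta $\beta_i$. Configurations with equally many particles and holes are dense in $\mathbb T_M$. This settles $s=0$.

Let $A(s)$ be a real polynomial in finitely many $I_n$, with coefficients independent of $s$, and let $m(s)$ be the maximum of its spectrum. A compact subset of $\R^{\mathbb N}$ is determined by the maxima of polynomials on it. So it is enough to prove that $m$ is constant. The $I_n$ are analytic in $s$ by Proposition~\ref{prop:growth}, so $m$ is Lipschitz. We show that $m'=0$ at every $s\in(0,1)$ where this derivative exists.

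At such a point take a character $\chi$ with $\chi(A)=m$, and the state $\varpi$ of Lemma~\ref{lem:state}. The function $m(s')-\varpi(A(s'))$ is nonnegative and vanishes at $s'=s$. So $m'=\varpi(\d_sA)$. By the Cauchy--Schwarz inequality, $\varpi(XY)=\varpi(YX)=\chi(X)\varpi(Y)$ for $X\in\mathcal A$. It remains to show that $\varpi(\d_sI_n)=0$.

Let $\nabla$ be the derivative in $s$ at fixed $w_0$. The function $\rho$ depends only on $s\theta$, so $s^{q+1}w_q$ is a function of $sw_0$ alone. Hence $s\nabla w_q=w_0v_q-(q+1)w_q$, and \eqref{eq:dilaton} gives
$$
s\d_s\oG_q=\oOm_{1,q}-(q+1)\oG_q=\overline y_q+s\,\oQ_{\nabla w_q},\qquad q\ge1 .
$$
Also $\d_s\oG_0=0$ and $\nabla w_0=0$. Thus $\varpi(\d_s\oQ_\varphi)=\varpi(\oQ_{\nabla\varphi})$ for $\varphi=h*\rho$, where $h$ is a fixed polynomial. This extends to fixed $h\in\cO$ by continuity, and to $h$ depending analytically on $s$ by the Leibniz rule. Since $\nabla w_0^n=0$, the proposition is proved.
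\end{proof}

Now let $s=1$. The spectral theorem gives a projection-valued measure on each $\mathbb T_M$, and these measures are compatible as $M$ grows. Let the $\theta_i$ be the nonzero numbers among $w_0^{-1}(\alpha_j)$ and $w_0^{-1}(-\beta_j)$. The powers of $w_0$ span a dense subspace of $\cO_0$, so
\begin{equation}\label{eq:Q}
\oQ_\varphi=\sum_i\sgn(\theta_i)\varphi(\theta_i)+\gamma\,\varphi'(0),\qquad\varphi\in\cO_0 .
\end{equation}

\subsection{Completeness}

The operator $\gamma\ge0$ is the momentum that is not carried by particles or holes.

\begin{proposition}\label{prop:gamma}
We have $\gamma=0$ as an operator on $\F$.
\end{proposition}

\begin{proof}
We have $\overline E(it)=it\,\oQ_{\varphi_t}$, where $\varphi_t=e^{it\theta}*\rho$ and $Q$ is extended complex linearly. Here $\varphi_t'(0)=1$ and $|\varphi_t|\le|w_0|$. Also $\varphi_t\to0$ pointwise as $t\to\infty$, by the Riemann--Lebesgue lemma. By \eqref{eq:Q} and dominated convergence,
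\begin{equation}\label{eq:gammalimit}
\overline E(it)/(it)\to\gamma\qquad\text{strongly on }\F_M .
\end{equation}

Let $\Psi=\mathsf a^*(f_1)\cdots\mathsf a^*(f_n)|0\rangle$, where the $f_j$ have compact support in $(0,\infty)$ and belong to the Gevrey class of order $4/3$. Such vectors span a dense subspace of $\F$. Put $\phi(k,t)=\langle\Psi,E_k(it)\Psi\rangle$. This is a finite sum of integrals, over hyperplanes $\sum a_i=k$, of symbols of $E(it)$ times fixed compactly supported Gevrey functions. By \eqref{eq:crude} and Cauchy's estimates, $|\d_k^j\phi|\le C^{j+1}j!^{4/3}e^{C|t|}$ for all $j$. So the Fourier transform of $\phi$ in $k$ is $O\big(e^{C|t|-c|x|^{3/4}}\big)$.

Take $F\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and let $R=T^{3/2}$. Since $R^{3/4}=T^{9/8}$, we get
$$
\phi(0,t)=\int\widehat{F_R}(k)\phi(k,t)\,dk+O(1),\qquad|t|\le T .
$$
We have $|\widehat{F_R}(k)|\le CR/(1+R^2k^2)$. Corollary~\ref{cor:average} with $K=1/R$ therefore gives $\int_0^T|\phi(0,t)|dt=O(T^{7/4})$. By \eqref{eq:gammalimit}, the same integral equals $\frac12\langle\Psi,\gamma\Psi\rangle T^2+o(T^2)$. Hence $\gamma\Psi=0$.
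\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:gamma}, the measure is concentrated on the set $\gamma=0$, which we identify with $\mathfrak X$. Part 1 follows from \eqref{eq:Q} and Proposition~\ref{prop:iso}. The measure is unique because the values of the $\oG_d$ determine those of the $I_n$. For band-limited $F$, part 2 is Corollary~\ref{cor:limit} combined with \eqref{eq:Q}. Both sides are bounded by $C\|F\|$ for $|t|\ge1$, so it extends to all $F\in\T$.
\end{proof}

\begin{remark}
The theorem describes the asymptotic observables. We do not construct wave operators, and we do not claim that the joint spectrum is simple or that the configurations are finite. For $\sigma+\mu\ne0$ we expect infinitely many rapidities to accumulate at $0$.
\end{remark}

\section{Examples}\label{sec:examples}

In this section we make the dispersion relation explicit. Define $\mathsf e$ by $w_1=\mathsf e(w_0)$. A particle of momentum $p>0$ has energy $\mathsf e(p)$, and a hole of momentum $p$ has energy $-\mathsf e(-p)$. We use Binet's formula
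$$
\int_0^\infty e^{-zy}\ell(y)\frac{dy}y=\log\Gamma^*(z),\qquad\Gamma^*(z):=\frac{\Gamma(z)}{\sqrt{2\pi}\,z^{z-1/2}e^{-z}} .
$$

\subsection{Quantum KdV hierarchy}

Let $\mu=0$ and $\sigma>0$. The case $\sigma<0$ is obtained by $\theta\mapsto-\theta$. From \eqref{eq:w} we get
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-z\theta}\rho(\pm\theta)\,d\theta=\frac1z\,\Gamma^*(z/\sigma)^{\mp1}.
\end{equation}

\begin{proposition}
The function $\mathsf e$ is strictly convex. The joint spectrum of the momentum $P$ and the energy $\oG_1$ is
$$
\{(p,H):\ p\ge0,\ -\mathsf e(-p)\le H\le\mathsf e(p)\}.
$$
Near $0$ we have $\mathsf e(p)=\frac{p^2}2+\frac{\sigma p^3}{36}+O(p^4)$. As $p\to+\infty$,
$$
\mathsf e(p)\sim\frac{\sigma p^3}{12},\qquad\mathsf e(-p)\sim\frac15\Big(\frac{9\pi^2}\sigma\Big)^{1/3}p^{5/3}.
$$
\end{proposition}

\begin{proof}
Differentiating \eqref{eq:volterra} gives $\theta\rho'=h_*'*\rho$. Since $h_*'<0$, the function $\rho$ is decreasing. We have $v_1'=1-w_0\rho'/\rho^2$, which is at least $1$ for $\theta\ge0$. For $\theta<0$, monotonicity gives $|\theta\rho'|\le\rho/2$ and $|w_0|\le|\theta|\rho$, so $v_1'\ge\frac12$. Thus $\mathsf e$ is strictly convex.

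Since $\mathsf e(0)=\mathsf e'(0)=0$, the energy $\sum\mathsf e(\alpha_i)-\sum\mathsf e(-\beta_i)$ at total momentum $p$ lies between $-\mathsf e(-p)$ and $\mathsf e(p)$. Both values are attained, and this slice of the Thoma cone is connected. This gives the spectrum.

The expansion at $0$ follows from $\rho=1-\sigma\theta/12+O(\theta^2)$. Karamata's Tauberian theorem, applied to \eqref{eq:laplace}, gives $w_0(\theta)\sim\sqrt{8\theta/\sigma}$ and $-w_0(-\theta)\sim\sqrt{8\sigma}\,\theta^{3/2}/(3\pi)$ as $\theta\to+\infty$. It remains to use $w_1'=w_0$.
\end{proof}

The two asymptotics are the energy of a phonon and the energy of the classical soliton $u=-\sigma b^2\cosh^{-2}(bx)$. They agree with those found in \cite{PM15}. Since $v_1$ is injective, the limiting distribution of momentum over velocities, $\sum_i|w_0(\theta_i)|\,\delta_{v_1(\theta_i)}$, determines the whole configuration.

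\subsection{Quantum ILW hierarchy}

Let $\sigma>0>\mu$. This covers every depth $\Delta>0$ and every real coupling $\sigma+\mu$ in \eqref{eq:H}. Now
$$
\int_0^\infty e^{-z\theta}\rho(\pm\theta)\,d\theta=\frac1z\left(\frac{\Gamma^*(z/|\mu|)}{\Gamma^*(z/\sigma)}\right)^{\pm1}.
$$
For $\sigma+\mu=0$ we get $\rho=1$, as we must, since $\Lambda(\sigma)\Lambda(-\sigma)=1$. In general, Karamata's theorem gives $\mathsf e(\pm p)\sim\frac12|\sigma/\mu|^{\pm1/2}p^2$ as $p\to+\infty$. So the two branches pass from free fermions of mass $1$ at small momentum to excitations with reciprocal masses at large momentum.

\appendix

\section{Estimates on the Fock space}

In this section we prove the two lemmas of Section~\ref{sec:line} that do not depend on the hierarchy.

\subsection{Proof of Lemma~\ref{lem:bounds}}

We start from
$$
\int_{b_i>0}\|p_{b_1}\cdots p_{b_l}\Psi\|^2db\le\langle\Psi,P^l\Psi\rangle\le M^l\|\Psi\|^2 .
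$$
Consider a normally ordered monomial with $m$ creation and $l$ annihilation operators, where $n=m+l$. Suppose that its kernel is bounded by $S\,\phi(\sum a_i)$, where $S$ is a constant and $\phi$ is a positive measure. Its norm is at most $M^{n/2}$ times the norm of the integral operator with this kernel between the $L^2$-spaces of the simplices of total momentum at most $M$. If $m,l\ge1$, Schur's test bounds the norm of the monomial by
\begin{equation}\label{eq:mixed}
\frac{M^{n-1}S\,\phi(\R)}{\sqrt{(m-1)!\,(l-1)!}} .
\end{equation}
If $m=0$, let $S(k)$ be the supremum of the symbol over $a_i\ge0$, $\sum a_i=k$. By the Cauchy--Schwarz inequality, the modes $X_k$ of the monomial satisfy
\begin{equation}\label{eq:pure}
\int_0^\eta\|X_k\Psi\|^2dk\le M^n\|\Psi\|^2\sup_{k\le\eta}V(k),\qquad\|X[F]\|^2\le M^n\int_0^M|\widehat F(k)|^2V(k)\,dk,
\end{equation}
where $V(k)=S(k)^2k^{n-1}/(n-1)!$. The case $l=0$ is adjoint to this one. With the coefficient $1/(m!\,l!)$, the resulting norm bounds contain a factor $C^nn!^{-3/2}$. So they can be summed against $|f|_{r,\kappa}$ for large $r$. This proves part 1.

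If $f$ has order at least $2$, then $V(k)=O(k)$. The quantities $\int|\widehat{F_R}|$ and $\int_0^\infty k|\widehat{F_R}|^2$ do not depend on $R$. This gives the bounds of part 2. It is then enough to check strong convergence for a single monomial, band-limited $F$, and a vector $\Psi$ with a fixed number of particles and a smooth wave function compactly supported in the open orthant. For $m,l\ge1$ it follows from the continuity of $k\mapsto X_k\Psi$. For $m=0$ the operator kills $\Psi$ when $R$ is large. For $l=0$ it creates a vector whose norm tends to $0$.

If $f$ has order at least $3$, then \eqref{eq:mixed} shows that $\overline f$ has norm at most $CM'^2$ on $\F_{M'}$, for every $M'\le M$. As $\overline f$ commutes with $P$, part 3 follows. \qed

\subsection{Proof of Lemma~\ref{lem:positivity}}

We combine the localization map of \cite{DG99} with an elementary quantum energy inequality, of the kind studied in \cite{FH05}. Write $f=\lambda u^2/2+g$, where $g$ has order at least $3$. Then $\lambda\ge0$, since $\overline f=\lambda P+O(P^2)$. We regard each $f^{(n)}$ as a field by itself. The main step is to prove that
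\begin{equation}\label{eq:J}
\sum_nf^{(n)}[J_R^n]\ge-o(1)\qquad\text{for }J\in\T,\ |J|\le1 .
\end{equation}
The series converges uniformly in $R$, because $\|J^n\|\le C^n$ and $r$ is arbitrary. After convolution with a positive band-limited kernel, we may assume that $J$ is band-limited.

Take smooth even functions $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=0$ on $[-\eta,\eta]$ and $\chi_2=0$ outside $[-2\eta,2\eta]$. A subscript $\chi$ on a field will mean that its symbols are multiplied by $\prod\chi(a_i)$. We claim that
\begin{equation}\label{eq:split}
\limsup_{R\to\infty}\Big\|\sum_nf^{(n)}[J_R^n]-\sum_nf^{(n)}_{\chi_1}[J_R^n]-\frac\lambda2(u^2)_{\chi_2}[J_R^2]\Big\|\le C\sqrt\eta .
\end{equation}
For the term $u^2$, the symbol of the difference is $O(1/R)$, since $a_1+a_2=O(1/R)$. For $g$, the symbol of the difference is supported where some $|a_i|\le2\eta$. The monomials with $m=0$ or $l=0$ tend to zero by \eqref{eq:pure}, because now $V(k)=O(k^2)$. If $m=l=1$, the symbol is $O(\eta+1/R)$. In the other cases, the small variable either lies on a side with at least two variables, or forces the total momentum on the other side to be $O(\eta+1/R)$. Either way one of the two integrals in Schur's test gains a factor $O(\eta+1/R)$. This proves \eqref{eq:split}.

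To bound the last term of \eqref{eq:split} from below, put $U=J_R\cdot\chi_2(-i\d_x)u$. Then
$$
\frac12(u^2)_{\chi_2}[J_R^2]=\int_0^\infty\Big(U_k^*U_k-\big\|U_k|0\rangle\big\|^2\Big)dk\ge-\int_0^\infty k^2|\widehat{J_R}(k)|^2dk=-O(1/R).
$$

For the middle term, consider the contraction $\mathsf j$ of $L^2(0,\infty)$ given by
$$
(\mathsf j\psi)(a)=\int\widehat{J_R}(a'-a)\chi_1(a')\psi(a')\,da'.
$$
Let $\Gamma\colon\F\to\F\otimes\F$ be the second quantization of the isometry $\big(\mathsf j,(1-\mathsf j^*\mathsf j)^{1/2}\big)$. A vector of $\F_M$ contains at most $M/\eta$ bosons of momentum at least $\eta$, and $\mathsf j$ changes the momentum of each by $O(1/R)$. So $\Gamma\F_M\subset\F_{2M}\otimes\F$ for large $R$, and therefore $\Gamma^*(\overline f\otimes1)\Gamma\ge0$ on $\F_M$. This operator is obtained from $\overline f$ by the substitution $\mathsf a\mapsto\mathsf j\mathsf a$. Its kernels are
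$$
\int f^{(n)}(a-b)\,\delta\Big(\sum a_i-\sum b_i\Big)\prod_i\sqrt{1-b_i/a_i}\ \chi_1(a_i)\,\widehat{J_R}(b_i)\,db .
$$
For large $R$, only monomials with $n\le2M/\eta$ and $m,l\ge1$ contribute. Replace $f^{(n)}(a-b)\prod\sqrt{1-b_i/a_i}$ by $f^{(n)}(a)$. By \eqref{eq:mixed} this changes the operator by $O(1/R)$, and it turns it into $\sum_nf^{(n)}_{\chi_1}[J_R^n]$. Letting $\eta\to0$ in \eqref{eq:split}, we obtain \eqref{eq:J}.

Finally, let $\zeta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Apply \eqref{eq:J} to $J=\zeta((F-y)/\epsilon)$ and integrate over $y\in[-\epsilon,\sup F]$. Since $F\ge0$, we have $\int J^ndy=F+\epsilon\int_0^1\zeta^n$. Hence
$$
f[F_R]\ge-\epsilon\sum_n\big\|\overline{f^{(n)}}\big\|-o(1).
$$
As $\epsilon>0$ is arbitrary, the lemma is proved. \qed

\begin{thebibliography}{FJMM17}

\bibitem[BBL09]{BBL09} T. Bargheer, N. Beisert, F. Loebbert, \emph{Long-range deformations for integrable spin chains}, J. Phys. A 42 (2009), 285205.

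\bibitem[BO13]{BO13} A. Borodin, G. Olshanski, \emph{Markov dynamics on the Thoma cone: a model of time-dependent determinantal processes with infinitely many particles}, Electron. J. Probab. 18 (2013).

\bibitem[BPP21]{BPP21} M. Borsi, B. Pozsgay, L. Pristy\'ak, \emph{Current operators in integrable models: a review}, arXiv:2103.12160.

\bibitem[BD]{BD} D. Buchholz, W. Dybalski, \emph{Scattering in relativistic quantum field theory: basic concepts, tools, and results}, arXiv:math-ph/0509047.

\bibitem[BH26]{BH26} A. Buryak, A. Hernandez Rodriguez, \emph{Quantum hierarchies of the ILW and BO equations and the DR cycles on the moduli spaces of curves}, arXiv:2610.01841.

\bibitem[BR16]{BR16} A. Buryak, P. Rossi, \emph{Double ramification cycles and quantum integrable systems}, Lett. Math. Phys. 106 (2016), 289--317. Numbering refers to the arXiv version.

\bibitem[DG99]{DG99} J. Derezi\'nski, C. G\'erard, \emph{Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians}, Rev. Math. Phys. 11 (1999), 383--450.

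\bibitem[Dub16]{Dub16} B. Dubrovin, \emph{Symplectic field theory of a disk, quantum integrable systems, and Schur polynomials}, Ann. Henri Poincar\'e 17 (2016), 1595--1613.

\bibitem[DT11]{DT11} W. Dybalski, Y. Tanimoto, \emph{Asymptotic completeness in a class of massless relativistic quantum field theories}, arXiv:1006.5430.

\bibitem[ES83]{ES83} W. Eckhaus, P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983), 97--116.

\bibitem[FJMM17]{FJMM17} B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, \emph{Finite type modules and Bethe ansatz for quantum toroidal $\mathfrak{gl}_1$}, Comm. Math. Phys. 356 (2017), 285--327.

\bibitem[FH05]{FH05} C. J. Fewster, S. Hollands, \emph{Quantum energy inequalities in two-dimensional conformal field theory}, Rev. Math. Phys. 17 (2005), 577--612.

\bibitem[GGM26]{GGM26} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.

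\bibitem[IR24]{IR24} J.-W. van Ittersum, G. Ruzza, \emph{Quantum KdV hierarchy and quasimodular forms}, Commun. Number Theory Phys. 18 (2024).

\bibitem[Lec08]{Lec08} G. Lechner, \emph{Construction of quantum field theories with factorizing S-matrices}, Comm. Math. Phys. 277 (2008), 821--860.

\bibitem[Lit13]{Lit13} A. V. Litvinov, \emph{On spectrum of ILW hierarchy in conformal field theory}, JHEP 11 (2013), 155.

\bibitem[Mat23]{Mat23} K. A. Matveev, \emph{Elementary excitations of a system of one-dimensional chiral fermions with short-range interactions}, arXiv:2302.01964.

\bibitem[Mum83]{Mum83} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in: Arithmetic and Geometry II, Birkh\"auser, 1983, 271--328.

\bibitem[OP06]{OP06} A. Okounkov, R. Pandharipande, \emph{Gromov--Witten theory, Hurwitz theory, and completed cycles}, Ann. of Math. 163 (2006), 517--560.

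\bibitem[Pog01]{Pog01} A. K. Pogrebkov, \emph{Quantizing the KdV equation}, Theoret. and Math. Phys. 129 (2001), 1586--1595.

\bibitem[Pog03]{Pog03} A. K. Pogrebkov, \emph{Boson-fermion correspondence and quantum integrable and dispersionless models}, Russian Math. Surveys 58 (2003), 1003--1037.

\bibitem[PM15]{PM15} M. Pustilnik, K. A. Matveev, \emph{Fate of classical solitons in one-dimensional quantum systems}, Phys. Rev. B 92 (2015), 195146.

\bibitem[RY21]{RY21} G. Ruzza, D. Yang, \emph{On the spectral problem of the quantum KdV hierarchy}, J. Phys. A 54 (2021), 374001.

\bibitem[SZ17]{SZ17} F. A. Smirnov, A. B. Zamolodchikov, \emph{On space of integrable quantum field theories}, Nucl. Phys. B 915 (2017), 363--383.

\bibitem[Spe25]{Spe25} P. Spelier, \emph{Splitting formulas for the logarithmic double ramification cycle}, arXiv:2504.09726.

\bibitem[YS20]{YS20} T. Yoshimura, H. Spohn, \emph{Collision rate ansatz for quantum integrable systems}, SciPost Phys. 9 (2020), 040.

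\end{thebibliography}

\end{document}
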